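# Strange duality for K3 and abelian surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Le Potier's strange duality on every projective K3 or abelian surface, for primitive Mukai vectors of positive square (square at least 6 in the abelian case). The surface need not be generic, and the ranks and first Chern classes are arbitrary. In particular we prove Oprea's conjecture that strange duality identifies the dual of one Verlinde bundle with the Fourier–Mukai transform of the other, whenever neither Albanese fibre is a point.

## 1. Results

Let $S$ be a complex projective K3 or abelian surface. Its algebraic Mukai lattice has pairing $\langle a,b\rangle=-\chi(a,b)$. Fix primitive vectors $v,w$ of positive square with $\langle v,w\rangle=0$. If $S$ is abelian, assume $v^2,w^2\ge6$.

Let $\sigma$ be a stability condition in Bridgeland's distinguished component, with no strictly semistable objects of class $v$ or $w$. Let $X,Y$ be the moduli spaces of $\sigma$-stable objects of classes $v,w$, and assume their phases satisfy $0<\phi_Y-\phi_X<1$. For $E\in X$ and $F\in Y$, the complex $\mathrm{RHom}(E,F)$ lies in degrees $0,1$ and has rank $0$. So $\mathcal L=\det \mathrm{RHom}(E,F)^{-1}$ has a canonical section $\theta$, vanishing exactly where $\mathrm{Hom}(E,F)\ne0$.

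Put $K=Y$ if $S$ is K3. If $S$ is abelian, let $K$ be a fibre of the Albanese map $F\mapsto(\det F,\det\widehat F)$. Then $\mathcal L|_{X\times K}=L_w\boxtimes L_v$, and $\theta$ defines the *strange duality map*
$$\mathsf{SD}:H^0(K,L_v)^\vee\longrightarrow H^0(X,L_w).$$
With $d_v=v^2/2$ and $d_w=w^2/2$, one has [MO2, MO3]
$$\chi(K,L_v)=\chi(X,L_w)=h:=\begin{cases}\binom{d_v+d_w+2}{d_v+1}&S\text{ K3},\\[3pt] \frac{d_w^2}{d_v+d_w}\binom{d_v+d_w}{d_v}&S\text{ abelian}.\end{cases}\tag{1}$$

We call $\sigma$ *adapted* if its normalized central charge is close to the orthogonal projection onto $\mathbb Rv+\mathbb Rw$; see §3. Every $\sigma$ as above deforms to an adapted one.

**Theorem 1.**

(a) *The rank of $\mathsf{SD}$ is either $0$ or $h$.*

(b) *If $\sigma$ is adapted, $\mathsf{SD}$ is an isomorphism.*

(c) *Suppose $L_v$ and $L_w$ are movable (on the Albanese fibres, if $S$ is abelian). If $S$ is K3, then $\mathsf{SD}$ is zero or an isomorphism. If $S$ is abelian, it is an isomorphism.*

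In the classical notation this gives the following.

**Corollary 2.** *Let $M_v,M_w$ be Gieseker moduli spaces for a generic polarization $H$. Assume $v,w$ are primitive of positive rank, with squares as above, $\chi(v\cdot w)=0$ and $c_1(v\cdot w)\cdot H>0$. Assume both theta bundles are movable, as in (c). Put $\Theta=\{(E,F):\mathbb H^0(E\otimes^{\mathbf L}F)\ne0\}$.*

(i) *If $S$ is K3 and $\Theta\neq M_v\times M_w$, the map $H^0(M_v,\Theta_w)^\vee\to H^0(M_w,\Theta_v)$ is an isomorphism.*

(ii) *If $S$ is abelian, $\Theta$ is a divisor and all three duality maps of [MO2] are isomorphisms. So is Oprea's map of Verlinde bundles $\mathsf j^*\mathbf E(v,w)^\vee\to\widehat{\mathbf E(w,v)}$.*

Thus Conjecture 1 of [O] holds under its hypotheses (A.1) and (A.2) whenever $d_v,d_w>1$. Nonprimitive vectors are not treated here.

### Previous work

Strange duality for curves is due to Belkale [Be] and Marian–Oprea [MO1]. For K3 and abelian surfaces, the best results I know are these.

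- **K3 surfaces.** The duality holds for two Hilbert schemes and in some low-dimensional cases (see [MO3]). When one vector is isotropic, it holds in the form "zero or an isomorphism" [BM2]. Marian and Oprea proved it, under numerical bounds, for elliptic surfaces with both fibre degrees $1$, and for generic $(S,H)$ with $c_1(v)=c_1(w)=H$ [MO4]. See also [MO5, Mak].
- **Abelian surfaces.** It holds in rank one, for products of elliptic curves with fibre degrees $1$, and for generic $(S,H)$ with $c_1(v)=c_1(w)=H$ and negative Euler characteristics [MO6, BMOY]. Oprea [O] proved that the two Verlinde bundles are abstractly isomorphic when the ranks divide the first Chern classes.

The known duality theorems in higher rank and dimension proceed by reduction to Hilbert schemes. The proof below is direct.

### Method

A relation $\sum c_j\theta(-,F_j)=0$ defines a cohomology class $\kappa$ on the theta divisor. That divisor is swept out by curves: fix an extension $G$ of $F$ by $E$, and vary the quotient $G\to F$. We integrate $\kappa$ along these curves in two ways. A Chern class computation shows that the result is nonzero (§6), while an identity in K-theory shows that it is zero (§7).

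The kernel of $G\to F$ may be unstable. So we first extend the relation to a derived stack containing unstable objects (§4).

The use of Quot schemes is inspired by [MO1]. We also use Markman's local description of the Ext complex [Mar], and Teleman's quantization theorem [Te] in Halpern-Leistner's derived form [HL2].

## 2. Conventions and standard facts

Functors, fibre products and zero loci are derived unless called classical. *Connective* means concentrated in degrees $\le0$. Put $m=\dim Y=w^2+2$, and let $\mathcal Y\to Y$ be the classical $\mathbb G_m$-gerbe carrying the universal object. By Serre duality, $(E,F)\mapsto(F,E[1])$ exchanges the roles of $X$ and $Y$ and preserves $\theta$.

We use the following facts [BM1, MYY, Y1, Y2].

**(F1)** The spaces $X,Y$ are smooth, connected and projective, and $K$ is irreducible holomorphic symplectic. A family $U$ of objects over a smooth projective $B$ has a class $\tau_U\in H^{2,0}(B)$, the Künneth component of $\mathrm{ch}_2(U)$ along $H^{0,2}(S)$. It is additive in $U$. For the universal objects it is the symplectic form; we write $\tau$ for that of $Y$. Stable objects have square $\ge-2$, and semistable objects exist in every class of positive square.

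**(F2)** For $U$ of class $u\in w^\perp$, put $L_u=\det\mathrm{RHom}(U,-)^{-1}$ on $Y$. The map $u\mapsto c_1(L_u|_K)$ is injective. If $Z(w)\in i\mathbb R_{>0}$ and $\operatorname{Re}Z=\langle-,\xi\rangle$, then $\xi$ gives an ample class on $Y$.

Formula (1) and its mirror image also compute the Euler characteristics of powers of the theta bundles. In particular their top self-intersections are positive. The cited computations use only the deformation type and Beauville form of $K$ and, in the abelian case, the étale cover $K\times S\times\widehat S\to Y$. They therefore apply to moduli of complexes.

**(F3)** For any $U$, let $\rho(U)\in\operatorname{Pic}\mathcal Y$ be the class of $\det\mathrm{RHom}(U,-)^{-1}$. If $S$ is K3, $\operatorname{Pic}\mathcal Y$ is discrete.

If $S$ is abelian, then on each Mukai class $\rho$ is identified with $U\mapsto(\det U,\det\widehat U)$, by [O, Theorem 1] or Grothendieck–Riemann–Roch. So $\rho|_Y$ is the Albanese fibration, which is smooth over a four-dimensional base. The group $\Gamma=S\times\widehat S$ acts on objects, preserving stability and $\theta$. If $v(U)^2\ne0$, the map $g\mapsto\rho(gU)$ is a translate of an isogeny.

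**(F4)** Let $S$ be abelian. Join two generic stability conditions by a path along which the class of (F2) stays in the interior of the movable cone of $K$. Then the objects stable for both form an open set whose complement has codimension at least $2$ in each moduli space [Y2, §3.3].

## 3. Adapted stability conditions

Identify $\mathbb Rv+\mathbb Rw$ isometrically with $\mathbb C$, so that $v\in\mathbb R_{>0}$ and $w\in i\mathbb R_{>0}$. Write $u=u'+u''$, with $u'$ in this plane and $u''$ orthogonal to it. By the Hodge index theorem, $|u''|^2:=-\langle u'',u''\rangle$ is positive definite.

Using the $\widetilde{GL}_2^+$-action, normalize $\sigma$ so that $\phi_X=0$, $\phi_Y=\frac12$ and
$$Z(u)=u'+\varepsilon(u'')$$
for a linear map $\varepsilon$. Since $\ker Z$ is negative definite, $\|\varepsilon\|<1$.

Put $Z_t(u)=u'+t\varepsilon(u'')$ for $0<t\le1$. By [Br] this path lifts to stability conditions $\sigma_t$ with $\sigma_1=\sigma$. In the K3 case this requires that no $Z_t$ kill a $(-2)$-class.

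We call $\sigma$ **adapted** if $\|\varepsilon\|<\varepsilon_0$, where $\varepsilon_0$ is given by the next lemma.

**Lemma 3.** *There is $\varepsilon_0>0$, depending only on $v,w$ and the lattice, such that $\|\varepsilon\|<\varepsilon_0$ implies:*

(i) *$L_w$ and $L_v$ are big and nef on $X$ and $Y$, and on their Albanese fibres.*

(ii) *If $0<\operatorname{Re}Z(u)<|v|$ and $0\le\operatorname{Im}Z(u)\le|w|$, then $\langle u,v+w-u\rangle>0$.*

*Proof.* (i) Only finitely many classes satisfy $u^2\ge-2$ and $|u'|\le|v|+|w|+|u''|/2$. For $\|\varepsilon\|\le\frac12$, they include all $(-2)$-classes killed by some $Z_t$. They also include all stable factors of $\sigma_t$-semistable objects of class $v$ or $w$.

For small $\|\varepsilon\|$, the signs of $\operatorname{Re}Z_t$ and $\operatorname{Im}Z_t$ on this finite set are independent of $t\in(0,1]$. Hence $\sigma_t$ exists. Moreover the set of $t$ admitting a strictly semistable object of class $v$ or $w$ is open and closed, so it is empty. Thus $X$ and $Y$ do not depend on $t$. Letting $t\to0$ in (F2) gives nefness, and bigness follows from (F2).

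(ii) Put $c=(v+w)/2$. The hypothesis gives $|Z(u)-c|<|c|$. Hence
$$\langle u,v+w-u\rangle=|c|^2-|u'-c|^2+|u''|^2>|u''|\big((1-\|\varepsilon\|^2)|u''|-2\|\varepsilon\||c|\big).$$
The vectors $u''$ form a lattice, so the right side is nonnegative for small $\|\varepsilon\|$. ∎

**Lemma 4.** *Suppose the path $\sigma_t$ exists. If $\theta(E,F)\ne0$, then $E$ and $F$ are $\sigma_t$-stable for all $t\in(0,1]$.*

*Proof.* Let $t_0>0$ be the largest value at which this fails. Both objects are $\sigma_{t_0}$-semistable. By symmetry, assume $E$ has a proper nonzero subobject $U$ of phase $0$, of class $u$.

We have $\mathrm{Hom}(E/U,F)\subset\mathrm{Hom}(E,F)=0$ and $\mathrm{Ext}^2(E/U,F)=0$. So $\langle u,w\rangle=\chi(E/U,F)\le0$.

The affine function $\operatorname{Im}Z_t(u)$ vanishes at $t_0$. By stability it is negative just above $t_0$. It is therefore positive at $t=0$, which says $\langle u,w\rangle>0$. This is a contradiction. ∎

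The main step is the following.

**Theorem 5.** *If $\sigma$ is adapted, $\mathsf{SD}$ is injective.*

*Proof of Theorem 1, given Theorem 5.* Part (b) follows from Lemma 3(i), Kawamata–Viehweg vanishing and (1).

For arbitrary $\sigma$, perturb $\varepsilon$ to be very general without changing $X,Y$. Then $\sigma_t$ exists for all $t\in(0,1]$, and is generic and adapted for small $t$.

Suppose $\theta\ne0$. By Lemma 4, dense open subsets of $X$ and $K$ are also open in the corresponding spaces for $\sigma_t$, compatibly with $\theta$. The rank of $\mathsf{SD}$ can be computed on dense open subsets. This proves (a).

For (c) on a K3 surface, a movable class of positive square is big and nef on a birational hyperkähler model [BM2]. So both spaces of sections have dimension $h$, and (a) applies.

On an abelian surface, the class of (F2) for $\sigma_t$ is $(1-t)v/|v|+t\xi$. This lies in the interior of the movable cone, and the same holds for $X$. By (F4), $\mathsf{SD}$ is the same map for $\sigma$ and $\sigma_t$, so (b) applies. ∎

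In §§4–7, $\sigma$ is adapted. After a small perturbation, we may assume that $Z$ becomes rational upon rescaling its real and imaginary parts.

## 4. Extending relations to unstable objects

Let $\mathfrak M$ be the derived stack [TV] of objects $E$ of class $v$ such that

- all Harder–Narasimhan (HN) factors of $E$ have phase in $(-\frac12,\frac12)$;
- every step $U$ of the HN filtration satisfies $\operatorname{Im}Z(U)\le|w|$.

These conditions are open and allow finitely many HN types. So $\mathfrak M$ is quasi-smooth and of finite type [To]. Its HN strata form a $\Theta$-stratification [HL1, §6]. On $\mathfrak M\times\mathcal Y$ the complex $\mathrm{RHom}(E,F)$ still has amplitude $[0,1]$, so $\mathcal L$ and $\theta$ extend to $\mathfrak M\times Y$.

Fix $F_0\in K$ and put $L=\mathcal L|_{\mathfrak M\times F_0}$. Let $\Pi$ be the component of $\operatorname{Pic}Y$ containing $L_v$; it is a point if $S$ is K3. Let $\mathcal U$ be the Poincaré bundle on $\Pi\times Y$, trivialized along $F_0$. Since $H^1(K,\mathcal O)=0$, we have $\mathcal U|_{\Pi\times K}=\mathcal O\boxtimes L_v$.

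As $\mathfrak M$ is derived, $\mathcal L\otimes L^{-1}$ is classified by a map to the *derived* Picard scheme $\mathbf R\Pi$. Put
$$\mathfrak M'=\mathfrak M\times_{\mathbf R\Pi}\Pi,\qquad \rho:\mathfrak M'\to\Pi .$$
On $\mathfrak M'\times Y$ we then have $\mathcal L=L\otimes\mathcal U$.

**Proposition 6.** *Restriction $H^0(\mathfrak M',L)\to H^0(X,L_w)$ is bijective, and $\rho_*L$ is connective.*

*Proof.* We use the quantization theorem [HL2, Proposition 2.1.3]; see also [HL3, Lemma 2.8]. It implies the following. Let $i:\mathfrak S\to\mathfrak X$ be a closed derived $\Theta$-stratum, with signs chosen so that its normal complex $\mathcal N$ has negative weights. If $i^!L$ has negative weights, then
$$R\Gamma(\mathfrak X,L)\cong R\Gamma(\mathfrak X\setminus\mathfrak S,L).$$
In our case the stack and the strata are quasi-smooth, so $i^!L$ is a shift of $L\otimes\det\mathcal N$.

Consider a stratum with HN factors $E_1,\dots,E_l$ of decreasing phase, given weights $a_1>\dots>a_l$. On its centre, $\mathcal N=\bigoplus_{i<j}\mathrm{RHom}(E_i,E_j)[1]$, and $L$ has weight $-\sum a_i\langle v(E_i),w\rangle$. With $u_j=v(E_1)+\dots+v(E_j)$, the weight of $L\otimes\det\mathcal N$ is
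$$-\sum_{j<l}(a_j-a_{j+1})\,\langle u_j,\,v+w-u_j\rangle .$$
This is negative by Lemma 3(ii). Removing the strata one at a time gives $R\Gamma(\mathfrak M,L)=R\Gamma(\mathfrak M^{ss},L)$.

The truncation of $\mathfrak M^{ss}$ is a $\mathbb G_m$-gerbe over $X$. Its obstruction bundle $\mathrm{Ext}^2(E,E)$ is a trivial line bundle. So the cohomology sheaves of $\mathcal O_{\mathfrak M^{ss}}$ are $\mathcal O$ in degrees $0$ and $-1$. By Lemma 3(i) and Kawamata–Viehweg, $R\Gamma(\mathfrak M,L)$ is connective with $H^0=H^0(X,L_w)$.

Connectivity also holds over every affine open subset of $\Pi$. Indeed, $\rho(E)=\rho(\operatorname{gr}E)$, so the stratification restricts to its preimage. Also $L_w$ has no higher cohomology on the fibres of $X\to\Pi$.

Finally, let $\Sigma=\operatorname{Sym}\big(\bigoplus_{i\ge2}H^i(Y,\mathcal O)^\vee[i-1]\big)$. Exponentiating the tautological class in $H^1(\operatorname{Spec}\Sigma\times Y,\mathcal O)$ gives a map $\Pi\times\operatorname{Spec}\Sigma\to\mathbf R\Pi$. It is an isomorphism on truncations and tangent complexes, hence an equivalence. Passing from $\mathfrak M$ to $\mathfrak M'$ therefore applies $-\otimes_\Sigma\mathbb C$ to cohomology. This preserves connective complexes and their $H^0$. ∎

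## 5. A family of Quot curves

A *test family* is a family $G$ of objects over a smooth connected projective variety $B$ such that

- $A=\mathrm{RHom}(G,F)$ on $B\times\mathcal Y$ has amplitude $[0,1]$ and rank $2-m$;
- $\beta=\rho(G_b)$ is independent of $b$.

**Lemma 7.** *For every $\beta$ in the component of $\operatorname{Pic}\mathcal Y$ determined by $v+w$, there is a test family of class $v+w$ with this $\beta$ such that:*

(i) $\tau_G^{m/2-1}\neq0$;

(ii) *for $F\in Y$, the fibre of every nonzero map $G_b\to F$ lies in $\mathfrak M$.*

*Proof.* Let $V$ be a component of $\{\rho(E)+\rho(F)=\beta\}\subset X\times Y$. It is smooth, and we claim it is symplectic for $\tau_E+\tau_F$.

This needs proof only for abelian $S$. The diagonal action gives an étale map $V\times\Gamma\to X\times Y$, by (F3). The mixed Künneth term of the pulled-back form is linear in the $H^1(V)$-component of $\mathrm{ch}(E\oplus F)$. That component vanishes because $\rho(E\oplus F)$ is constant. So the form is a direct sum, and its restriction to $V$ is nondegenerate.

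The bundle $\mathcal L|_V$ is nontrivial, so $\theta$ vanishes on some prime divisor of $V$. On this divisor the two-form has generic rank $\dim V-2\ge m-2$, and $\mathrm{Ext}^1(F,E)\ne0$ at every point. Choose a smooth connected projective $B$ surjecting onto it and carrying a family of nonsplit extensions $E\to G\to F$. To do so, projectivize $\mathrm{Ext}^1$, kill the Brauer class, and resolve a dominating component. Then (i) holds by additivity of $\tau_U$.

Since the extension is nonsplit, $\mathrm{Hom}(F'',G_b)=0$ for every stable $F''$ of phase $\frac12$. So $G_b$ has phases in $[0,\frac12)$, and $G$ is a test family.

Let $E'$ be the fibre of a nonzero map $\psi:G_b\to F'$ with $F'\in Y$. Its phases lie in $[-\frac12,\frac12)$. The phase $-\frac12$ does not occur, because
$$\mathrm{Ext}^{-1}(E',F'')=\ker\big(\mathrm{Hom}(F',F'')\to\mathrm{Hom}(G_b,F'')\big)=0 .$$
The part of $E'$ of phase $\ge0$ is $\ker\psi$, taken in the heart of phases $[0,1)$. So its $\operatorname{Im}Z$ is at most $\operatorname{Im}Z(G_b)=|w|$. This proves (ii). ∎

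### The curves

For any test family, let $C$ be the derived scheme of triples $(b,F,\psi)$ with $0\ne\psi\in\mathrm{Hom}(G_b,F)$. Concretely, write $A=[A^0\to A^1]$. Then $C$ is the zero locus of a section $\zeta$ of $A^1(1)$ on the Severi–Brauer scheme $\mathbb P=\mathbb P(A^0)\to B\times Y$.

So $p:C\to B$ is proper and quasi-smooth of relative dimension $1$. For each complex $\mathcal K$ on $B$, duality gives a natural trace map
$$p_*:H^j(C,\omega_p\otimes p^*\mathcal K)\to H^{j-1}(B,\mathcal K).$$

Let $E$ be the fibre of $\psi$. On $C\times\mathcal Y$, with $F'$ the second variable, there is a triangle
$$R=\mathrm{RHom}(F,F')\longrightarrow A=\mathrm{RHom}(G,F')\longrightarrow N=\mathrm{RHom}(E,F').\tag{2}$$
The complex $N$ has amplitude $[0,1]$ and rank $0$, so it defines $\mathcal L$ and $\theta$. For any base $T$ over which $\theta$ is defined, write $\Theta_T\subset T\times Y$ for its zero locus.

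Define $r:Y\to\Pi$ by $r(F)=\beta-\rho(F)$. For a general test family, $\Pi$ denotes the component of $\operatorname{Pic}Y$ containing the image. By (2), $\mathcal L$ is pulled back from the classical stack $B\times\mathcal Y\times Y$. Hence $\mathcal L=L\otimes\mathcal U$, where $L=\mathcal L|_{F'=F_0}$ and $C$ maps to $\Pi$ by $r(F)$. For the family of Lemma 7, $E$ therefore defines a map $C\to\mathfrak M'$ over $\Pi$.

Put $M=(r,\mathrm{id})^*\mathcal U$, a line bundle on $Y$. Serre duality and the triviality of $\det\mathrm{RHom}(F,F)$ give
$$M\cong\det\mathrm{RHom}(G_b,-)^{-1}\otimes\det\mathrm{RHom}(F_0,-).\tag{3}$$
For $T\to\Pi$, put $T^\sharp=T\times_{\Pi,r}Y$. On $T^\sharp$, the bundle $L\otimes\mathcal U$ restricts to $L\boxtimes M$.

### A smooth universal model

We will prove identities on $C$ by pulling them back from a smooth stack.

Let $\mathrm{Perf}_n$ be the smooth higher Artin stack of complexes of amplitude $[0,1]$ and rank $n$. Its charts are spaces of matrices. Let $\mathcal W$ parametrize pairs $(F,F')\in\mathcal Y\times\mathcal Y$ together with a map $R\to A$, where $A\in\mathrm{Perf}_{2-m}$ and the cone $N$ lies in $\mathrm{Perf}_0$. The triangle (2) defines a map $C\times\mathcal Y\to\mathcal W$. We tacitly restrict to sufficiently large quasi-compact open substacks.

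The tangent complex of $\mathcal W$ over $\mathcal Y\times\mathcal Y$ is $N^\vee\otimes A[1]$, which lies in degrees $\le0$. So $\mathcal W$ is smooth over $\mathcal Y\times\mathcal Y$. Consider three classical closed substacks:

- $D=\{\theta=0\}$;
- $\mathcal W_\Delta=\{F\cong F'\}$, which is smooth of codimension $m$;
- $J=\{H^0(A)\ne0\}$, defined by maximal minors.

**Lemma 8.**

(i) *$D$ is a Cartier divisor containing $\mathcal W_\Delta$ and $J$. Moreover $J$ is the derived preimage of the determinantal locus in $\mathrm{Perf}_{2-m}$.*

(ii) *On $\mathcal W_\Delta$, let $Q=\mathrm{cone}(R^{\le1}\to A)\in\mathrm{Perf}_1$, where $R^{\le1}$ is the canonical truncation. Then $\det Q=\det N$. Let $\nu\in H^0(T_Y\otimes\mathcal L)$ be the composite $\det Q\to Q\to T_Y$, the first map being given by maximal minors. The derivative of $\theta$ in the variable $F'$ along $\mathcal W_\Delta$ is $\pm\tau(\nu,-)$.*

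*Proof.* (i) Off the diagonal, $R$ is a vector bundle placed in degree $1$. There $\mathcal W$ is smooth over both $\mathrm{Perf}_0$ and $\mathrm{Perf}_{2-m}$. So $D$ is a divisor. Off the diagonal, $J$ is reduced of codimension $m-1$, and it lies in $D$ because $H^0(A)\subset H^0(N)$.

As $\mathcal W_\Delta$ has codimension $m$, $J$ has the expected codimension everywhere. By Eagon–Northcott it equals the derived preimage and is Cohen–Macaulay. Hence it is reduced and $J\subset D$. On $\mathcal W_\Delta$, $H^1(N)$ surjects onto $H^2(R)\ne0$, so $\mathcal W_\Delta\subset D$.

(ii) On the diagonal, $R$ has cohomology sheaves $\mathcal O,T_Y,\mathcal O$. This gives $\det Q=\det N$. In normal coordinates $x$ to the diagonal, $R$ is locally $[\mathcal O\to T_Y\to\mathcal O]$, with differentials $x$ and $\tau(x,-)$ modulo $x^2$ [Mar].

Locally $N$ is therefore the square matrix
$$(T_Y\oplus A^0)/\mathcal O\longrightarrow\mathcal O\oplus A^1 .$$
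Its first row is $(\tau(x,-),0)$ modulo $x^2$. At $x=0$, the remaining rows are the differential of $Q$. Expanding along the first row gives $\theta=\pm\tau(x,\nu)+O(x^2)$. ∎

Pulling back $\mathcal W_\Delta\subset D$ lifts the graph $F'=F$ to a map $\delta:C\to\Theta_C$.

The scheme $C$ is open in the total space of $A$ over $B\times\mathcal Y$. The tangent complex of $\mathcal Y$ is $R^{\le1}[1]$, and it acts on $A$ by composition. So $Q$ pulls back to the relative tangent complex of $p$, compatibly with the maps to $T_Y$. In particular
$$\omega_p=\delta^*\mathcal L=L\otimes M .$$

## 6. A nonzero trace

Let $\theta$ be a section of $L\boxtimes M$ on $T^\sharp$, with zero locus $\Theta^\sharp$. Differentiating relative to $T$ gives $d\theta\in H^0(\Theta^\sharp,L\otimes M\otimes\Omega_{Y/\Pi})$. We write $\iota_\gamma$ for contraction with a class $\gamma\in H^{m-1}(Y,T_{Y/\Pi})$.

**Lemma 9.** *Suppose the pushforward of $L$ from $T$ to $\Pi$ is connective, and $M$ has no higher cohomology on the fibres of $r$. Then $H^{m-1}(T^\sharp,L\boxtimes M)=0$. Hence the boundary map*
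$$\partial:H^{m-1}(\Theta^\sharp,L\boxtimes M)\to H^m(T^\sharp,\mathcal O)$$
*is injective. It sends $\iota_\gamma d\theta$ to the pullback of $\pm\iota_\gamma c_1(M)\in H^m(Y,\mathcal O)$.*

*Proof.* The group is the cohomology of a connective complex on $\Pi$, in degree $m-1>\dim\Pi$. So it vanishes.

Local relative connections on $M$ give local extensions of $d\theta$ to $T^\sharp$. These differ by $\theta$ times the Atiyah cocycle of $M$. This proves the last assertion. ∎

For a test family $G$, define
$$\lambda_G(\gamma)=p_*\delta^*(\iota_\gamma d\theta)\in H^{m-2}(B,\mathcal O).$$

**Proposition 10.** *For the family of Lemma 7, $\lambda_G\ne0$.*

*Proof. Step 1.* Put $\gamma^\flat=\iota_\gamma\tau\in H^{m-1}(Y,\Omega^1)$. We show that for every test family,
$$\lambda_G(\gamma)=\pm\int_Y\gamma^\flat\, c_{m-1}(-A).\tag{4}$$
By Lemma 8(ii), $\delta^*\iota_\gamma d\theta=\pm\iota_\nu\gamma^\flat$. Let $n=\operatorname{rank}A^1$. By the definition of $\nu$ through maximal minors, $\iota_\nu$ is the map
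$$\alpha\mapsto\pm\,\alpha\wedge d\zeta_1\wedge\dots\wedge d\zeta_n$$
into $\omega_p=\omega_{\mathbb P/B}\otimes\det A^1(1)$.

The Gysin image of $d\zeta_1\wedge\dots\wedge d\zeta_n$ in $H^n(\mathbb P,\Omega^n)$ is $c_n(A^1(1))$. For the zero section of a vector bundle this is Grothendieck's cycle class, and the general case follows by pullback along $\zeta$. Finally, $c_n(A^1(1))$ pushes forward to $c_{m-1}(-A)$ on $B\times Y$, by Porteous's formula. This proves (4).

*Step 2.* Consider any test family for which $M$ has no higher cohomology on the fibres of $r$. We show
$$\iota_\gamma c_1(M)=0\ \Longrightarrow\ \lambda_G(\gamma)=0.\tag{5}$$
Let $T=[\mathrm{Tot}(r_*M)/\mathbb G_m]$, with its tautological line bundle $L$ and its tautological section of $L\boxtimes M$ on $T^\sharp$. The section $\theta|_{C^\sharp}$ is pulled back along a map $C\to T$. By Lemma 9, $\iota_\gamma d\theta$ already vanishes over $T$.

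*Step 3.* Now let $G$ be as in Lemma 7. The lattice $w^\perp$ has rank at least $2$. So we can choose $u\in w^\perp$ near the ample ray of (F2) and not proportional to $v$. Then $L_u$ is ample, $u^2>0$ and $\operatorname{Re}Z(u)>0$.

Choose a semistable $U$ of class $u$ and phase in $(-\frac12,\frac12)$. Then $G\oplus U$ is a test family, and by (3) its line bundle $M$ has the class of $L_v\otimes L_u$. The Chern classes of $\mathrm{RHom}(U,-)$ have type $(j,j)$ on $Y$, and $\gamma^\flat$ kills those with $j\ge2$. So (4) gives
$$\lambda_{G\oplus U}(\gamma)=\pm\lambda_G(\gamma)\pm\int_Y\gamma^\flat\,c_1(L_u)\,c_{m-2}(-A).$$

Only the component of $c_{m-2}(-A)$ in $H^{0,m-2}(B)\otimes H^{m-2,0}(Y)$ contributes. Projection to $H^{0,*}(B)\otimes H^{*,0}(Y)$ is a ring homomorphism. By Grothendieck–Riemann–Roch, it sends $\mathrm{ch}_j(A)$ to zero for $j>2$, and $\mathrm{ch}_2(A)$ to a nonzero multiple of $\bar\tau_G\otimes\tau$. It sends $\mathrm{ch}_1(A)$ to zero, because $\rho(G)$ is constant.

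The relevant component is therefore a nonzero multiple of $(\bar\tau_G\otimes\tau)^{m/2-1}$. Contracting the identity $c_1(L_u)\tau^{m/2}=0$ with $\gamma$, we obtain
$$\lambda_{G\oplus U}(\gamma)=\pm\lambda_G(\gamma)+c\,\bar\tau_G^{\,m/2-1}\int_Y\iota_\gamma c_1(L_u)\,\tau^{m/2},\qquad c\ne0 .$$

By (F2), $c_1(L_v\otimes L_u)$ and $c_1(L_u)$ are independent in $H^1(Y,\Omega_{Y/\Pi})$. By Serre duality, some $\gamma$ kills the first but not the second. For this $\gamma$ the left side vanishes by (5), and the last term is nonzero by Lemma 7(i). Hence $\lambda_G(\gamma)\neq0$. ∎

## 7. Proof of Theorem 5

Suppose $0\ne\ell\in H^0(K,L_v)^\vee$ lies in the kernel of $\mathsf{SD}$.

### Choices

For a family as in Lemma 7, let $J_B\subset B\times Y$ be the classical determinantal locus of $A$, with ideal sheaf $\mathcal I$. Let $Y^\circ\subset Y$ be a dense open set over which $\mathcal I$ is flat. We can arrange that $K$ meets $Y^\circ$, and that some $s\in H^0(Y,M)$ has $\ell(s|_K)\ne0$.

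For K3 surfaces this is clear. For abelian surfaces, all twists of $r_*M$ by $\operatorname{Pic}^0$ have no higher cohomology, by Lemma 3(i). So $r_*M$ is continuously globally generated [PP, Proposition 2.13]. By (3), we may thus choose $\beta$ so that $\ell$ is nonzero on $H^0(Y,M)$. Fix this $\beta$ and construct $B$. The nonvanishing persists when $(K,\ell)$ is replaced by a general $\Gamma$-translate, and such a translate meets $Y^\circ$. We form $\mathfrak M'$ and $M$ using this $K$.

Write $\ell=\sum c_j\,\mathrm{ev}_{F_j}$ with $F_j\in K\cap Y^\circ$, after trivializing $L_v$ at these points. Then $\mathcal L|_{\mathfrak M'\times F_j}=L$, and Proposition 6 gives
$$\sum c_j\,\theta(-,F_j)=0\quad\text{in }H^0(\mathfrak M',L).\tag{6}$$

### The class $\kappa$

Trivialize $\omega_Y$. The Gysin maps $\mathcal O_{F_j}[-m]\to\mathcal O_Y$ all induce the same nonzero class $\eta\in H^m(Y,\mathcal O)$. Fix homotopies between the induced maps $\mathbb C[-m]\to R\Gamma(Y,\mathcal O)$.

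Let $T$ be any base, with projection $\pi:T\times Y\to T$. For a map of perfect complexes $\mathcal J\to\mathcal O$ on $T\times Y$, put
$$\mathcal G(\mathcal J)=\mathrm{cone}\Big(\bigoplus_j\mathcal J|_{T\times F_j}\to\mathcal O_T\Big).$$
The Gysin maps give a morphism
$$\mathcal G(\mathcal J)\longrightarrow\pi_*\,\mathrm{cone}(\mathcal J\to\mathcal O)[m],\tag{7}$$
natural in $T$ and in $\mathcal J\to\mathcal O$.

Take $T=\mathfrak M'$ and $\theta:\mathcal L^{-1}\to\mathcal O$. By (6), the vector $(c_j)$ lifts to a class $\kappa_0\in H^{-1}(\mathfrak M',L\otimes\mathcal G(\mathcal L^{-1}))$. Let
$$\kappa\in H^{m-1}(\Theta_{\mathfrak M'},L)$$
be its image under (7). The boundary of $\kappa$ is pulled back from the Gysin class $\sum c_j[\Pi\times F_j]\in H^m(\Pi\times Y,\mathcal U^{-1})$.

Pull $\kappa$ back to $\Theta_C$, and put
$$I=p_*(s\cdot\delta^*\kappa)\in H^{m-2}(B,\mathcal O).$$
We show that $I\ne0$ and that $I=0$.

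### First computation: $I\neq0$

Restrict $\kappa$ to the zero locus of $\theta$ in $\mathfrak M'^\sharp$. The description of its boundary gives $\partial(s\kappa)=\pm\ell(s)\eta$.

By Proposition 10 and (F2), we can choose $\gamma$ with $\lambda_G(\gamma)\ne0$ and $\iota_\gamma c_1(M)=\eta$. Lemma 9 applies to $\mathfrak M'$ by Proposition 6. It gives $s\kappa=\pm\ell(s)\,\iota_\gamma d\theta$. Hence
$$I=\pm\ell(s)\lambda_G(\gamma)\ne0 .$$

### Second computation: $I=0$

Fix $k\ge m$ such that $\mathcal Y$ has a line bundle of weight $k$. All complexes below have weight $-k$ in the variable $F'$. We twist them by this line bundle, without further mention, so that they descend to $Y$.

Let $\mathcal K$ be a complex on $\Theta_C$ whose pushforward to $C\times Y$ is perfect. Multiplication by $\kappa$ is a map $\pi_*\mathcal K\to\pi_*\mathcal K\otimes L[m-1]$ of perfect complexes on $C$. It has a trace
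$$\mathrm{tr}(\mathcal K)\in H^{m-1}(C,L).$$
This trace is additive in $\mathcal K$, and its formation commutes with base change. As $\mathcal W$ is smooth, pullback along $\Theta_C\to D$ makes it a homomorphism on $K_0(\mathrm{Coh}\,D)$. By dévissage, it is then defined and additive on all perfect complexes on $\mathcal W$ with set-theoretic support in $D$.

The triangle $N^\vee\to A^\vee\to R^\vee$ filters the derived symmetric power $\mathrm{Sym}^kA^\vee$. The graded pieces are $\mathrm{Sym}^iN^\vee\otimes\mathrm{Sym}^{k-i}R^\vee$.

All these complexes are supported in $D$. Indeed, $N$ is acyclic off $D$. Off $J$ and $\mathcal W_\Delta$ respectively, $A$ and $R$ are vector bundles of rank $m-2<k$ placed in degree $1$, so their $k$-th symmetric powers vanish. Therefore
$$\mathrm{tr}(\mathrm{Sym}^kA^\vee)=\mathrm{tr}(\mathrm{Sym}^kR^\vee)+\sum_{i\ge1}\mathrm{tr}(\mathrm{Sym}^iN^\vee\otimes\mathrm{Sym}^{k-i}R^\vee).\tag{8}$$
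We apply $p_*(s\cdot-)$ to each term.

**The terms with $i\ge1$ give zero.** By dévissage on $\mathrm{Perf}_0$, replace $\mathrm{Sym}^iN^\vee$ by a combination of sheaves on the universal divisor $\{\theta=0\}$. The resulting complexes on $\Theta_C$ are pulled back from the base $\mathfrak M'\times_\Pi\mathcal Y$, and so is $\kappa$. Hence $s$ times the trace is pulled back from $H^{m-1}(\mathfrak M'^\sharp,L\boxtimes M)$. This group vanishes by Lemma 9.

**The left side gives zero.** By dévissage on $\mathrm{Perf}_{2-m}$ and Lemma 8(i), replace $\mathrm{Sym}^kA^\vee$ by a combination of sheaves on the universal determinantal locus. Their pullbacks to $B\times Y$ are bounded complexes whose cohomology sheaves are $\mathcal O_{J_B}$-modules. So it suffices to treat $\mathrm{tr}(p^*\mathcal K)$ for $\mathcal K$ coherent on $J_B$. Here $\kappa$ acts through the map $C\times_BJ_B\to\Theta_C$ induced by $J\subset D$.

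That map gives a morphism $\mathcal L^{-1}\to p^*\mathcal I$ over $\mathcal O$. It sends $\kappa_0$ to a class
$$\kappa_1\in H^{-1}(C,L\otimes p^*\mathcal G(\mathcal I)).$$
On $B$, consider the composite
$$f:\mathcal G(\mathcal I)\to\pi_*\mathcal O_{J_B}[m]\to\mathcal O_B[m].$$
The first map is (7), and the second is the trace of the action on $\pi_*\mathcal K$. By naturality of (7), $\mathrm{tr}(p^*\mathcal K)=(p^*f)(\kappa_1)$. So
$$p_*(s\cdot\mathrm{tr}(p^*\mathcal K))=f\big(p_*(s\kappa_1)\big),\qquad p_*(s\kappa_1)\in H^{-2}(B,\mathcal G(\mathcal I)).$$
Since $F_j\in Y^\circ$, each $\mathcal I|_{B\times F_j}$ is a sheaf. Thus $\mathcal G(\mathcal I)$ lies in degrees $-1,0$, and this group vanishes.

**The remaining term gives $(k-\frac m2+1)I$.** By dévissage on $\mathcal Y\times\mathcal Y$, the class of $\mathrm{Sym}^kR^\vee$ is a combination of sheaves on the diagonal, of some total rank $e$. These pull back to perfect complexes on the graph. So $\mathrm{tr}(\mathrm{Sym}^kR^\vee)=e\,\delta^*\kappa$.

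The integer $e$ is the Euler characteristic of $\mathrm{Sym}^kR^\vee$ on a transversal slice to the diagonal. Filtering by powers of $x$, we may compute it using the linear part of the local model in Lemma 8, whose symmetric power also has cohomology of finite length. The graded Euler characteristic is the coefficient of $z^k$ in
$$\frac{(1-zq)^m}{(1-z)(1-zq^2)(1-q)^m}.$$
Since $k\ge m$ and $m$ is even, partial fractions give $(1-q^{2k-m+2})/(1-q^2)$. Setting $q=1$ yields $e=k-\frac m2+1\neq0$.

Thus (8) gives $I=0$, contradicting the first computation. This proves Theorem 5, and with it Theorem 1. ∎

## 8. Proof of Corollary 2

We have $R\Gamma(E\otimes^{\mathbf L}F)=\mathrm{RHom}(E^\vee,F)$ and $\mu(E^\vee)<\mu(F)$. Choose a $B$-field proportional to $H$, with slope between these two slopes, and take the volume large.

The Gieseker stable sheaves $F$, and the derived duals $E^\vee$ of the Gieseker stable sheaves $E$, are then exactly the Bridgeland stable objects of their classes [Br, To, BM2, MYY]. Their phases are slightly positive and slightly negative, respectively. So Theorem 1(c) applies to $(v^\vee,w)$. This proves (i).

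In the abelian case, Theorem 1(c) shows that $\Theta$ is a divisor. By symmetry it also gives the duality between any Albanese fibre of $M_v$ and all of $M_w$. These maps are the fibres of Oprea's morphism [O, §2.4], which is therefore an isomorphism.

The other two maps of [MO2] concern the subspaces $M^\pm$ on which only the determinant, or only the determinant of the Fourier–Mukai transform, is fixed. They are the preimages of $P=S\times0$ and $P=0\times\widehat S$. Each $P$ is its own annihilator in $S\times\widehat S$.

Restriction of sections gives a map
$$\widehat{\mathbf E(w,v)}|_P\to H^0(M_w^\pm,\Theta_v)\otimes\mathcal O_P.$$
It is an isomorphism on $H^2$, by the formula for the direct image of the Poincaré bundle. Compose it with Oprea's isomorphism and take $H^2(P,-)$. By Serre duality, the resulting isomorphism is contraction with $\theta$,
$$H^0(M_v^\pm,\Theta_w)^\vee\to H^0(M_w^\pm,\Theta_v).$$
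This proves (ii). ∎
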